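\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}

\title[Optimal Sobolev Embeddings on Noncommutative Tori]{Optimal Sobolev Embeddings on Noncommutative Tori\\[4pt] and the Brjuno Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We determine, for every noncommutative torus $\TT^d_\theta$, all $s>0$ and all $1\leq p<q\leq\infty$, when the Sobolev space $H^{s,p}$ embeds in $L^q$ and when the embedding is compact. The answer depends on the arithmetic of $\theta$: for almost every $\theta$ the threshold exponents are those of dimension $d/2$. On the irrational two-torus, $H^1$ embeds in the $C^*$-algebra if and only if $\theta$ is a Brjuno number, and the best constant is $1/4\pi$ times the Brjuno sum of $\theta$, up to a uniformly bounded error.
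\end{abstract}

\maketitle
\tableofcontents
\parskip 1ex

\section{Introduction}

This paper solves the problem of finding the optimal Sobolev embeddings $H^{s,p}\subset L^q$ on a noncommutative torus $\TT^d_\theta$. For each deformation matrix $\theta$ we give a necessary and sufficient condition for the embedding to hold, endpoints included, and we compute its norm up to factors independent of $\theta$. For the two-torus the condition is expressed through the continued fraction of $\theta$.

Sobolev spaces on noncommutative tori were studied by Spera \cite{spera}, and they enter the theory of the quantum Hall effect \cite{bes}. Xiong, Xu and Yin \cite{xxy} developed their theory systematically and proved the embedding theorems with the classical exponents: in particular $H^{s,p}\subset L^q$ for $1<p<q<\infty$ and $s=d(1/p-1/q)$. For related heat kernel estimates and endpoint results see \cite{jm,arh,sttz}. These exponents do not involve $\theta$, and neither does the spectrum of the Laplacian. The completely bounded Fourier multipliers of $L^p$ are also independent of $\theta$ \cite{cxy}, although Ricard \cite{ric} found that bounded multipliers behave differently. To our knowledge, the optimal Sobolev exponents have not been determined for irrational $\theta$.

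We find that the classical exponents are almost never the optimal ones. On an ordinary torus they cannot be improved because a function with frequencies up to $R$ can concentrate on a set of measure $R^{-d}$. On $\TT^d_\theta$ the place of $R^d$ is taken by
$$
D(R)=\Big(R^d\cdot\#\big\{(k,n)\in\ZZ^d\times\ZZ^d~:~|k|\leq R,~|\theta k-n|\leq 1/R\big\}\Big)^{1/2},
$$
the geometric mean of the number of available Fourier modes and the number of those which are nearly central. As a result, the critical embedding quoted above is compact as soon as one entry of $\theta$ is irrational, and for almost every $\theta$ one needs only half as many derivatives as in the commutative case.

The classical inequality $\|x-\tau(x)\|_\infty^2\leq C\|\nabla x\|_2^2$ fails in two dimensions. On an irrational two-torus we prove that its best constant is
$$
C(\theta)=\frac{1}{4\pi}\sum_{n\geq0}\frac{\log q_{n+1}}{q_n}+O(1),
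$$
where $q_n$ are the denominators of the convergents of $\theta$. This is the series which, by the theorems of Brjuno \cite{brj} and Yoccoz \cite{yoc}, decides whether all holomorphic germs with rotation number $\theta$ can be linearised.

Several of our tools come from elsewhere. The upper bounds combine the exchange of two tensor factors, a familiar device in quantum information, with a Gaussian element of the kind studied by Boca and Manin \cite{boca,manin}. The lower bounds use states modelled on Rieffel's Heisenberg modules \cite{rie}, chosen by means of the split quadratic form behind the Morita equivalences of \cite{rs}. We pass from heat kernels to Sobolev inequalities as in \cite{var,jm}. At the endpoints we need a state which is concentrated at many scales at once. We obtain it from an approximate form of the principle that repeated measurement increases purity on average ({\em cf}.~\cite{mk}).

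In \S\ref{se:prelim} we fix notation and collect some facts on Gaussian sums. In \S\ref{se:heat} we prove matching upper and lower bounds for the heat semigroup, and in \S\ref{se:scales} we construct the states needed at the endpoints. The classification of the embeddings is Theorem~\ref{th:main} in \S\ref{se:sob}, where we also treat irrational and generic $\theta$. In \S\ref{se:two} we turn to the two-torus and prove the formula for $C(\theta)$, which is Theorem~\ref{th:brjuno}.

\section{Analytic and Arithmetic Preliminaries}\label{se:prelim}

We begin with the function spaces to be compared and with the counting function which will govern the comparison. We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. Unless stated otherwise, the constants depend only on $d$ and on fixed exponents such as $p,q,s$. They do not depend on $\theta$.

\subsection{Function spaces on $\TT^d_\theta$}
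Let $d\geq2$, let $\theta$ be a real skew-symmetric $d\times d$ matrix and put $\e(t)=\exp(2\pi i t)$. A {\em $\theta$-representation} is a family of unitaries $W_k$, $k\in\ZZ^d$, such that
$$
W_kW_l=\e(\tfrac12 k\cdot\theta l)\,W_{k+l}.
$$
In particular $W_0=1$ and $W_k^*=W_{-k}$. The algebra $A_\theta=C(\TT^d_\theta)$ is the $C^*$-algebra generated by the universal such family $U_k$. It has a faithful tracial state $\tau$, with $\tau(U_k)=0$ for $k\neq0$. A finite sum $x=\sum x_kU_k$ is a {\em polynomial}; it has {\em degree at most $R$} if $x_k=0$ for $|k|>R$.

We write $L^p$ for the noncommutative Lebesgue spaces of $\tau$, so that $L^\infty$ is the von Neumann algebra generated by $A_\theta$ on $L^2$. H\"older's inequality, duality, and complex and real interpolation hold for them as they do on a probability space \cite{px}. We also need the inequality \cite{fk}
\begin{equation}\label{super}
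\|x+y\|_q^q\geq\|x\|_q^q+\|y\|_q^q\qquad\text{for}\quad x,y\geq0,\quad 1\leq q<\infty .
\end{equation}

The torus $\TT^d=\RR^d/\ZZ^d$ acts by the trace-preserving automorphisms $\alpha_z(U_k)=\e(k\cdot z)U_k$, and $\int_{\TT^d}\alpha_z(x)\D z=\tau(x)1$. The Laplacian is given by $\Delta U_k=-4\pi^2|k|^2U_k$. We label its heat semigroup by a frequency $R>0$, setting
$$
H_R:=e^{\Delta/4\pi R^2},\qquad H_RU_k=g_R(k)U_k,\qquad g_R(k):=e^{-\pi|k|^2/R^2}.
$$
Being a Gaussian average of the $\alpha_z$, the map $H_R$ preserves positivity and is a contraction of every $L^p$. For $s>0$ the Bessel potential is
\begin{equation}\label{bessel}
J_s:=(1-\Delta)^{-s/2}=c_s\int_0^\infty R^{-s}e^{-1/4\pi R^2}H_R\,\frac{\mathrm{d}R}{R},
\end{equation}
where $c_s>0$ is a constant. The Sobolev space $H^{s,p}$ is $J_sL^p$, normed by $\|J_sx\|_{s,p}=\|x\|_p$, and $H^s:=H^{s,2}$. By the closed graph theorem, $H^{s,p}\subset L^q$ if and only if the operator norm $\|J_s\|_{p\to q}$ is finite.

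\subsection{Gaussian sums over lattices}
For a discrete subgroup $\Lambda$ of a Euclidean space, put $\Theta(\Lambda):=\sum_{x\in\Lambda}e^{-\pi|x|^2}$. Covolumes and duals are taken in the span of $\Lambda$. Poisson summation gives
\begin{equation}\label{poisson}
\Theta(\Lambda)=\frac{\Theta(\Lambda^*)}{\covol\Lambda}\geq\frac{1}{\covol\Lambda}.
\end{equation}
It also shows that the Gaussian sum over a translate of $\Lambda$ is at most $\Theta(\Lambda)$. So if $V$ is a subspace spanned by vectors of $\Lambda$, and $\Lambda'$ is the orthogonal projection of $\Lambda$ to $V^\perp$, summing over cosets gives
\begin{equation}\label{fibre}
\Theta(\Lambda)\leq\Theta(\Lambda\cap V)\,\Theta(\Lambda').
\end{equation}
Finally, let $K$ be a symmetric convex body and $a>0$. Each translate of $\tfrac12K$ contains at most $\#(\Lambda\cap K)$ points of $\Lambda$. Covering space by such translates, we get
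\begin{equation}\label{count}
\Theta(a\Lambda)\asymp\#(\Lambda\cap K),
\end{equation}
with constants depending only on $a$ and $K$.

\begin{defn}
For $R>0$ we set
\begin{gather*}
\Gamma_R:=\big\{\big(k/R,\,R(\theta k-n)\big)~:~k,n\in\ZZ^d\big\}\subset\RR^d\times\RR^d,\\
N(R):=\#\big\{(k,n)\in\ZZ^d\times\ZZ^d~:~|k|\leq R,~|\theta k-n|\leq1/R\big\},
\end{gather*}
and we call $D(R):=\big(R^dN(R)\big)^{1/2}$ the {\em concentration function} of $\TT^d_\theta$.
\end{defn}

From \eqref{count} we have $N(R)\asymp\Theta(a\Gamma_R)$ and $D(aR)\asymp D(R)$ for each fixed $a>0$; both will be used without comment. Moreover $D(R)\asymp1$ for $R\leq1$, while $R^{d/2}\leq D(R)\lesssim R^d$ for $R\geq1$.

\section{The Heat Semigroup}\label{se:heat}

Our aim in this section is to identify $D(R)$, up to constants, with the norm of $H_R$ from $L^1$ to $L^\infty$. For a state $\omega$ of $A_\theta$ we put
$$
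S_\omega(R):=\sum_{k\in\ZZ^d}g_R(k)\,|\omega(U_k)|^2 .
$$
This measures the concentration of $\omega$ at the length scale $1/R$.

\subsection{An uncertainty principle}
The upper bound is an explicit inequality. Its constant will matter in \S\ref{se:two}.

\begin{prop}\label{pr:upper}
For all unit vectors $\xi,\eta$ in any $\theta$-representation,
$$
\sum_k g_R(k)\,|\la W_k\xi,\eta\ra|^2\leq (R^2/2)^{d/4}\,\Theta(\Gamma_R/\sqrt2)^{1/2}\lesssim D(R).
$$
In particular $S_\omega(R)\lesssim D(R)$ for every state $\omega$.
\end{prop}

\proof
The unitaries $V_k:=W_k\otimes W_{-k}$ satisfy $V_kV_l=\e(k\cdot\theta l)V_{k+l}$ and $V_k^*=V_{-k}$. The operator $G:=\sum_kg_R(k)V_k$ is therefore self-adjoint, and the sum to be estimated is $\la G(\xi\otimes\eta),\eta\otimes\xi\ra$. We have $G^2=\sum_mc_mV_m$, where
$$
c_m=\sum_kg_R(k)g_R(m-k)\,\e(k\cdot\theta m)=e^{-\pi|m|^2/2R^2}\sum_ke^{-2\pi|k-m/2|^2/R^2}\,\e(k\cdot\theta m).
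$$
Poisson summation in $k$ gives
$$
|c_m|\leq(R^2/2)^{d/2}\,e^{-\pi|m|^2/2R^2}\sum_ne^{-\pi R^2|\theta m-n|^2/2}.
$$
Hence $\|G\|^2=\|G^2\|\leq\sum_m|c_m|\leq(R^2/2)^{d/2}\,\Theta(\Gamma_R/\sqrt2)$.
\endproof

Applying the Cauchy--Schwarz inequality to matrix coefficients in a faithful representation, we deduce that every polynomial $x$ satisfies
\begin{equation}\label{cs}
\|x\|_\infty^2\lesssim D(R)\sum_k|x_k|^2/g_R(k).
\end{equation}
Since $\|x\|_2^2\leq\|x\|_1\|x\|_\infty$, it follows that
\begin{equation}\label{nik}
\|x\|_\infty\lesssim D(R)^{1/2}\|x\|_2,\qquad\|x\|_\infty\lesssim D(R)\|x\|_1,\qquad\text{if $x$ has degree at most $2R$.}
\end{equation}

\subsection{Concentrated states}
To see that Proposition~\ref{pr:upper} is sharp we use a second bilinear form on $\Gamma_R$. Let $E$ be a Euclidean space of dimension $2d$, let $\iota$ be an orthogonal involution of $E$ with trace zero, and put $[x,y]:=\iota x\cdot y$. We say that a lattice $\Gamma$ of full rank in $E$ is {\em split} if it is even and unimodular for this form. It then has covolume one. With $\iota(x,y)=(y,x)$ the lattice $\Gamma_R$ is split, because the pairing of the vectors labelled by $(k,n)$ and $(l,m)$ is $-k\cdot m-l\cdot n$.

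\begin{lem}\label{le:iso}
Every split lattice $\Gamma$ has a primitive isotropic sublattice $\Gamma_0$ of rank $d$ such that $\Theta(\Gamma)\covol\Gamma_0\lesssim1$.
\end{lem}

\proof
We use induction, the case $d=0$ being trivial. First we find a non-zero isotropic $v\in\Gamma$ with $|v|\lesssim1$. Any non-zero vector with $|v|<\sqrt2$ will do, since $[v,v]$ is even and $|[v,v]|\leq|v|^2$. If there is no such vector, Minkowski's second theorem gives $2d$ independent vectors of bounded length in $\Gamma$. Their Gram matrix for $[\cdot,\cdot]$ lies in a finite set of integer matrices depending only on $d$. An indefinite unimodular form represents zero \cite[Ch.~V, \S2.2]{serre}, so some non-trivial combination of these vectors with bounded integer coefficients is isotropic. In either case we may divide $v$ by an integer to make it primitive.

The vectors $v$ and $\iota v$ are perpendicular, and $E':=\{v,\iota v\}^\perp$ is invariant under $\iota$, which has trace zero on it. Let $\Gamma'$ be the orthogonal projection of $\Gamma\cap(\iota v)^\perp$ to $E'$. With its form $[\cdot,\cdot]$ it is the quotient by $\ZZ v$ of $\{x\in\Gamma:[v,x]=0\}$, so it is again split. Since $[v,\Gamma]=\ZZ$, the projection of $\Gamma$ to $\RR\iota v$ is isometric to $|v|^{-1}\ZZ$. By \eqref{fibre} and \eqref{poisson},
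$$
\Theta(\Gamma)\leq\Theta(|v|\ZZ)\,\Theta(\Gamma')\,\Theta(|v|^{-1}\ZZ)=|v|^{-1}\Theta(|v|^{-1}\ZZ)^2\,\Theta(\Gamma')\lesssim|v|^{-1}\Theta(\Gamma').
$$
Choose $\Gamma_0'\subset\Gamma'$ by induction, and let $\Gamma_0$ be its inverse image in $\Gamma\cap(\iota v)^\perp$. This is primitive and isotropic of rank $d$, with covolume $|v|\covol\Gamma_0'$.
\endproof

\begin{prop}\label{pr:lower}
For every $R>0$ there is a state $\omega$ of $A_\theta$ with $S_\omega(R)\gtrsim D(R)$.
\end{prop}

\proof
Take $\Gamma_0\subset\Gamma_R$ as in Lemma~\ref{le:iso}, and let $M\subset\ZZ^d\times\ZZ^d$ be its set of labels $(k,n)$. Then $M$ is its own annihilator for the form $k\cdot m+l\cdot n$. Let $K$ be the projection of $M$ to the first factor, let $V$ be the real span of $K$, and put
$$
f:=\dim V,\qquad\bar K:=V\cap\ZZ^d,\qquad c:=\covol\bar K=\covol(V^\perp\cap\ZZ^d).
$$
The elements of $M$ with $k=0$ are exactly the $(0,n)$ with $n\in V^\perp\cap\ZZ^d$. So there is a rational bilinear form $b$ on $V$ with
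$$
b(l,k)=l\cdot n\qquad\text{for}\quad l\in V,\quad(k,n)\in M,
$$
and $b$ is skew-symmetric because $M$ is isotropic.

We claim that $K=\{k\in\bar K:b(\bar K,k)\subset\ZZ\}$. One inclusion is clear. Conversely, if $b(\cdot,k)$ is integral on $\bar K$, it is given by the scalar product with some $n\in\ZZ^d$. Then $(k,n)$ annihilates $M$ and so belongs to $M$. Thus $\e(b)$ is a non-degenerate alternating pairing on the finite group $\bar K/K$. This group has square order $Q^2$, and a maximal isotropic subgroup gives a lattice $L$ of index $Q$ in $\bar K$ with $b(L,L)\subset\ZZ$.

Define a skew-symmetric operator $\zeta$ on $V$ by $l\cdot\zeta k=l\cdot\theta k-b(l,k)$. Decompose $V$ into the kernel of $\zeta$ and orthogonal invariant planes, and take the Schr\"odinger representation with its Gaussian vector on each plane. We obtain unitaries $Z_x$, $x\in V$, and a unit vector $\xi$ with
$$
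Z_xZ_y=\e(\tfrac12x\cdot\zeta y)Z_{x+y},\qquad\la Z_x\xi,\xi\ra=e^{-\pi x\cdot|\zeta|x/2}.
$$
On $L$ write $b(k,l)=b_0(k,l)-b_0(l,k)$ with $b_0$ integral and bilinear. Then the operators $W_k:=(-1)^{b_0(k,k)}Z_k$, $k\in L$, satisfy the relations of a $\theta$-representation. Set $\omega(U_k):=\la W_k\xi,\xi\ra$ for $k\in L$, and $\omega(U_k):=0$ otherwise. Any polynomial can be written as $x=\sum_lU_ly_l$, where $l$ runs over representatives of $\ZZ^d/L$ and each $y_l$ is supported on $L$. Then $\omega(x^*x)=\sum_l\omega(y_l^*y_l)\geq0$, so $\omega$ extends to a state. By \eqref{poisson},
\begin{equation}\label{S-low}
S_\omega(R)=\sum_{k\in L}e^{-\pi k\cdot(R^{-2}+|\zeta|)k}\geq(Qc)^{-1}\det(R^{-2}+|\zeta|)^{-1/2},
\end{equation}
with the determinant taken on $V$.

It remains to compute the covolume of $\Gamma_0$. Its intersection with $0\times V^\perp$ has covolume $R^{d-f}c$. Its projection perpendicular to that subspace is $\{(k/R,R\zeta k):k\in K\}$, of covolume $Q^2cR^f\det(R^{-4}+|\zeta|^2)^{1/2}$. Together with \eqref{S-low} this gives
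$$
\covol\Gamma_0\geq2^{-d/2}R^dQ^2c^2\det(R^{-2}+|\zeta|)\geq2^{-d/2}R^d\,S_\omega(R)^{-2}.
$$
Therefore $S_\omega(R)^2\gtrsim R^d/\covol\Gamma_0\gtrsim R^d\,\Theta(\Gamma_R)\asymp D(R)^2$.
\endproof

The two propositions determine all the mapping norms of the heat semigroup.

\begin{thm}\label{th:heat}
For $R>0$ and $1\leq p\leq q\leq\infty$ we have $\|H_R\|_{p\to q}\asymp D(R)^{1/p-1/q}$.
\end{thm}

\proof
Since $H_R=H_{\sqrt2R}^2$, duality gives $\|H_R\|_{1\to\infty}=\|H_{\sqrt2R}\|^2_{2\to\infty}$. This is $\lesssim D(R)$ by \eqref{cs}. It is at least the squared norm of the functional $\omega\circ H_{\sqrt2R}$ on $L^2$, which is $S_\omega(R)$. Proposition~\ref{pr:lower} now settles the case $(p,q)=(1,\infty)$. Interpolation with the bounds $\|H_R\|_{a\to a}\leq1$ gives the upper estimate in general. For the lower one, factor $H_{R/\sqrt3}=H_R^3$ through $L^p$ and $L^q$ to obtain
$$
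D(R)\lesssim D(R)^{1-1/p}\,\|H_R\|_{p\to q}\,D(R)^{1/q},
$$
as required.
\endproof

\section{Concentration at Many Scales}\label{se:scales}

The state of Proposition~\ref{pr:lower} depends on $R$, whereas on a commutative torus a point mass serves for all $R$ together. Here we build a substitute for the point mass, by localising first at fine scales and then at successively coarser ones.

A {\em density} is a positive polynomial $\rho$ with $\tau(\rho)=1$; we identify it with the state $\tau(\rho\,\cdot\,)$. Fix an even Schwartz function $\varphi\geq0$ on $\RR^d$, of integral one, whose Fourier transform is supported in the unit ball. Fix also $\kappa\in(0,\tfrac12]$ such that $\hat\varphi\geq\tfrac12$ on the ball of radius $2\kappa$. We put
$$
F_R:=\int_{\RR^d}\varphi(w)\,\alpha_{w/R}\D w,\qquad P_R(\rho):=\|F_R\rho\|_2^2 .
$$
The map $F_R$ multiplies $U_k$ by $\hat\varphi(k/R)$. It sends densities to densities of degree at most $R$, and $P_R(\rho)\leq e^\pi S_\rho(R)$.

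\subsection{Localising a state}
We first need an element with which to localise.

\begin{lem}\label{le:spike}
For each $R>0$ there is a self-adjoint polynomial $y$ of degree at most $\kappa R$ with $\|y\|_2=1$ and $\|y^2\|_2^2\gtrsim D(R)$.
\end{lem}

\proof
Let $\lambda\geq1$, put $R_0:=\kappa R/\lambda$, and choose $\omega$ with $S_\omega(R_0)\gtrsim D(R_0)$. The terms of $S_\omega(R_0)$ with $|k|>\lambda R_0$ contribute at most
$$
e^{-\pi\lambda^2/2}S_\omega(\sqrt2R_0)\lesssim e^{-\pi\lambda^2/2}D(R_0).
$$
The constants so far do not depend on $\lambda$. Fixing $\lambda$ large in terms of $d$, we find that
$$
\Sigma:=\sum_{|k|\leq\kappa R}|\omega(U_k)|^2\gtrsim D(R_0)\asymp D(R).
$$
The polynomial $y:=\Sigma^{-1/2}\sum_{|k|\leq\kappa R}\omega(U_{-k})U_k$ is self-adjoint, with $\|y\|_2=1$ and $\omega(y)=\Sigma^{1/2}$. By \eqref{nik} we get $D(R)\lesssim\|y^2\|_\infty\lesssim D(R)^{1/2}\|y^2\|_2$.
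\endproof

With this $y$, put $y_z:=\alpha_z(y)$, so that $\int_{\TT^d}y_z^2\D z=1$. For a density $\rho$, the function $m(z):=\tau(y_z\rho y_z)$ is non-negative with integral one. Wherever $m(z)>0$ we have a new density $\rho_z:=y_z\rho y_z/m(z)$. On average this operation concentrates $\rho$ at the frequency $R$ and does little harm at much higher frequencies.

\begin{lem}\label{le:measure}
There are constants $c,C>0$, depending only on $d$, such that for every density $\rho$ and all $R'\geq R$:
\begin{enumerate}[\hspace{0.5cm}(i)]
\item $\int P_R(\rho_z)\,m(z)\D z\geq cD(R)$;
\item $\int P_{R'}(\rho_z)\,m(z)\D z\geq P_{R'}(\rho)-C(R/R')D(R')$.
\end{enumerate}
\end{lem}

\proof
Since $y_z^2$ has degree at most $2\kappa R$, the Cauchy--Schwarz inequality for Fourier coefficients gives $\tau(\rho_zy_z^2)\leq2\|y^2\|_2P_R(\rho_z)^{1/2}$. On the other hand,
$$
\int\tau(\rho_zy_z^2)\,m(z)\D z=\int\tau(\rho y_z^4)\D z=\tau(y^4)=\|y^2\|_2^2 .
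$$
So the integral in (i) is at least $\tfrac14\|y^2\|_2^2$, and Lemma~\ref{le:spike} applies.

For (ii), let $\mathcal{K}$ be the cone of positive polynomials of degree at most $2R'$. On it define $\Pi(u):=\|u\|_2^2/\tau(u)$, with $\Pi(0):=0$. The derivative of $\Pi$ at $u\neq0$ in a self-adjoint direction $x$ is
$$
2\tau(ux)/\tau(u)-\|u\|_2^2\,\tau(x)/\tau(u)^2 .
$$
By \eqref{nik} we have $\|u\|_\infty\lesssim D(R')\tau(u)$, so this is $O(D(R')\|x\|_1)$. Integrating along a segment,
\begin{equation}\label{lip}
|\Pi(u)-\Pi(v)|\lesssim D(R')\,\|u-v\|_1\qquad\text{for}\quad u,v\in\mathcal{K}.
\end{equation}
Put $\sigma:=F_{R'}\rho$ and consider the elements $u_z:=F_{R'}(y_z\rho y_z)$ and $v_z:=y_z\sigma y_z$ of $\mathcal{K}$. The integral in (ii) is $\int\Pi(u_z)\D z$.

The element $\sigma^{1/2}y_z^2\sigma^{1/2}$ has the same $L^2$-norm as $v_z$, and its integral over $z$ is $\sigma$. Since $\int\tau(v_z)\D z=1$, it follows that
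\begin{equation}\label{purity}
P_{R'}(\rho)=\|\sigma\|_2^2\leq\Big(\int\|v_z\|_2\D z\Big)^2\leq\int\Pi(v_z)\D z .
\end{equation}
To compare $u_z$ with $v_z$, write $y':=\alpha_{-w/R'}(y)$ and $y'_z:=\alpha_z(y')$. Then
$$
u_z-v_z=\int_{\RR^d}\varphi(w)\,\alpha_{w/R'}\big(y_z\rho y_z-y_z'\rho y_z'\big)\D w,
$$
and H\"older's inequality gives
$$
\|y_z\rho y_z-y_z'\rho y_z'\|_1\leq\|(y_z-y'_z)\rho^{1/2}\|_2\,\big(\|y_z\rho^{1/2}\|_2+\|y'_z\rho^{1/2}\|_2\big).
$$
Every polynomial $x$ satisfies $\int\|\alpha_z(x)\rho^{1/2}\|_2^2\D z=\|x\|_2^2$. So the integral of the right hand side over $z$ is at most $2\|y-y'\|_2\leq4\pi\kappa|w|R/R'$. Hence $\int\|u_z-v_z\|_1\D z\lesssim R/R'$, and (ii) follows from \eqref{lip} and \eqref{purity}.
\endproof

\subsection{Iteration over the scales}
The errors in Lemma~\ref{le:measure} form a geometric series when the scales are well separated. This lets us apply the lemma any number of times.

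\begin{prop}\label{pr:scales}
Given finitely many weights $w_0,\ldots,w_J\geq0$, there is a density $\rho$ with
$$
\sum_jw_j\,\frac{S_\rho(2^j)}{D(2^j)}\gtrsim\sum_jw_j .
$$
The constant depends only on $d$.
\end{prop}

\proof
With $c,C$ as in Lemma~\ref{le:measure}, choose an integer $\ell\geq1$ such that $2^{1-\ell}C\leq c/2$. Some residue class of indices modulo $\ell$ carries at least a fraction $1/\ell$ of the total weight. List the scales $2^j$ in this class as $R_1>R_2>\cdots>R_n$, with weights $w'_1,\ldots,w'_n$, and put
$$
\Phi_i(\rho):=\sum_{j\leq i}w'_j\,P_{R_j}(\rho)/D(R_j).
$$
Start from $\rho^{(0)}:=1$. Given $\rho^{(i-1)}$, apply Lemma~\ref{le:measure} with $R=R_i$. Among the resulting densities there is one, $\rho^{(i)}$, at which $\Phi_i$ is at least its average. Thus
$$
\Phi_i(\rho^{(i)})\geq\Phi_{i-1}(\rho^{(i-1)})+cw'_i-C\sum_{j<i}2^{-\ell(i-j)}w'_j .
$$
Summing over $i$ gives $\Phi_n(\rho^{(n)})\geq(c/2)\sum_iw'_i$. Since $P_R(\rho)\leq e^\pi S_\rho(R)$, the density $\rho^{(n)}$ has the required property.
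\endproof

\section{Sobolev Embeddings}\label{se:sob}

We can now decide every embedding $H^{s,p}\subset L^q$ in terms of the concentration function. Afterwards we estimate this function for rational, irrational and generic $\theta$.

\subsection{The classification}
Let $s>0$ and $1\leq p<q\leq\infty$. Put $\gamma:=1/p-1/q$ and
$$
\beta_j:=2^{-js}D(2^j)^{\gamma}\quad(j\geq0),\qquad
r:=\begin{cases}\infty&\text{if }1<p<q<\infty,\\ q&\text{if }p=1,~q<\infty,\\ p/(p-1)&\text{if }p>1,~q=\infty,\\ 1&\text{if }p=1,~q=\infty.\end{cases}
$$

\begin{thm}\label{th:main}
On $\TT^d_\theta$ we have $H^{s,p}\subset L^q$ if and only if $\beta\in\ell^r$. More precisely,
$$
\|J_s\|_{p\to q}\asymp\|\beta\|_{\ell^r},
$$
with constants independent of $\theta$. If $r=\infty$, the embedding is compact if and only if $\beta_j\to0$. If $r<\infty$, it is compact whenever it holds.
\end{thm}

\proof
Write $D_j:=D(2^j)$. Split the integral \eqref{bessel} as $J_s=\sum_{j\geq0}T_j$, using the range $(0,2]$ for $j=0$ and $(2^j,2^{j+1}]$ for $j\geq1$. Each $T_j$ preserves positivity and has a summable symbol, so it is compact from $L^p$ to $L^q$. By Theorem~\ref{th:heat},
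\begin{equation}\label{Tj}
\|T_j\|_{a\to b}\lesssim2^{-js}D_j^{1/a-1/b}\qquad\text{for}\quad1\leq a\leq b\leq\infty.
\end{equation}
For $j_0\geq0$ put $T:=\sum_{j\geq j_0}T_j$ and $A:=\|(\beta_j)_{j\geq j_0}\|_{\ell^r}$. In each case we show that $\|T\|_{p\to q}\lesssim A$. This gives the upper bound and the sufficient conditions for compactness.

{\em The case $1<p<q<\infty$.} For the upper bound we follow Varopoulos \cite{var}. For $j\geq j_0$ we have $D_j\leq(A2^{js})^{1/\gamma}$. Let $1<a<1/\gamma$ and $\lambda>0$. By \eqref{Tj}, the part of $T$ with $2^j>\lambda$ has norm $\lesssim\lambda^{-s}$ on $L^a$. The remaining part has norm $\lesssim\lambda^{-s}(A\lambda^s)^{1/a\gamma}$ from $L^a$ to $L^\infty$. Given $t>0$, choose $\lambda$ so that $\lambda^{-s}=At^{a\gamma}$. The $K$-functional of the couple $(L^a,L^\infty)$ then satisfies
$$
K(t,Tx)\lesssim At^{a\gamma}\|x\|_a .
$$
So $T$ has norm $\lesssim A$ from $L^a$ to $L^{b,\infty}$, where $1/b=1/a-\gamma$. As $1<p<1/\gamma$, we may interpolate between values of $a$ on either side of $p$. This gives the same bound from $L^p$ to $L^{q,p}\subset L^q$.

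Conversely, put $B_R:=R^{-s}(1-\Delta)^{s/2}H_R$ for $R\geq1$. These operators are uniformly bounded on $L^q$. Indeed, for an integer $n>s/2$, differentiating the Gaussian kernel gives $\|(1-\Delta)^ne^{t\Delta}\|_{q\to q}\lesssim1+t^{-n}$. Writing $(1-\Delta)^{s/2}=(1-\Delta)^nJ_{2n-s}$, we get for $t\leq1$
$$
\|(1-\Delta)^{s/2}e^{t\Delta}\|_{q\to q}\lesssim\int_0^\infty u^{n-s/2-1}e^{-u}\big(1+(t+u)^{-n}\big)\D u\lesssim t^{-s/2}.
$$
Now $R^{-s}H_R=B_RJ_s$, so Theorem~\ref{th:heat} gives $\beta_j\lesssim\|B_{2^j}J_s\|_{p\to q}\lesssim\|J_s\|_{p\to q}$. Also $B_R\to0$ on polynomials as $R\to\infty$, hence strongly on $L^q$. If $J_s$ is compact, then $B_RJ_s\to0$ in norm and so $\beta_j\to0$.

{\em The case $p=1$, $q<\infty$.} Let $\|x\|_1=1$. For $n\geq0$ let $x^{(n)}$ be the sum of the $T_jx$ over those $j\geq j_0$ with $2^n\leq D_j<2^{n+1}$. When there are such indices, let $j(n)$ be the least of them. By \eqref{Tj},
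$$
\|x^{(n)}\|_1+2^{-n}\|x^{(n)}\|_\infty\lesssim2^{-j(n)s}.
$$
The $J$-method description of $L^q=(L^1,L^\infty)_{\gamma,q}$ therefore gives
$$
\|Tx\|_q^q\lesssim\sum_n\big(2^{n\gamma}2^{-j(n)s}\big)^q\leq\sum_n\beta_{j(n)}^q\leq A^q .
$$

For the lower bound, let $\rho$ be a density and put $y_j:=2^{js}T_j\rho$ and $\sigma_j:=S_\rho(2^j)/D_j$. The symbol of $2^{js}T_j$ is $\gtrsim g_{2^j}^{1/2}$, as one sees from the range $2^{j+1/2}\leq R\leq2^{j+1}$ in \eqref{bessel}. Thus
$$
y_j\geq0,\qquad\|y_j\|_1\lesssim1,\qquad\|y_j\|_\infty\lesssim D_j,\qquad\|y_j\|_2^2\gtrsim\sigma_jD_j .
$$
If $q\leq2$ we have $\|y_j\|_2^2\leq\|y_j\|_q^q\|y_j\|_\infty^{2-q}$. If $q\geq2$ we have $\|y_j\|_2^{2(q-1)}\leq\|y_j\|_q^q\|y_j\|_1^{q-2}$. In both cases $\|y_j\|_q^q\gtrsim\sigma_j^\nu D_j^{q-1}$, with $\nu:=\max(1,q-1)$. By \eqref{super},
$$
\|J_s\rho\|_q^q\geq\sum_{j\leq J}\|T_j\rho\|_q^q\gtrsim\sum_{j\leq J}\beta_j^q\,\sigma_j^\nu .
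$$
Choose $\rho$ by Proposition~\ref{pr:scales} with weights $w_j=\beta_j^q$. By Jensen's inequality the last sum is $\gtrsim\sum_{j\leq J}\beta_j^q$, and $J$ was arbitrary.

{\em The cases with $q=\infty$.} For $p>1$ both estimates follow from the preceding case by duality. For $p=1$ the bound $\|T\|_{1\to\infty}\lesssim A$ follows by summing \eqref{Tj}, while
$$
\|J_s\|_{1\to\infty}=\|J_{s/2}\|_{1\to2}^2\gtrsim\sum_j2^{-js}D_j=\|\beta\|_{\ell^1}.
$$
This covers all cases.
\endproof

Polynomials are dense in $H^{s,p}$, so an embedding in $L^\infty$ takes its values in $A_\theta$. At the classical borderline $s=d/2$, $p=2$, the theorem says that
$$
H^{d/2}\subset A_\theta\qquad\text{if and only if}\qquad\sum_{j\geq0}\big(2^{-jd}N(2^j)\big)^{1/2}<\infty .
$$

\subsection{Dependence on the deformation matrix}
Away from the threshold, Theorem~\ref{th:main} involves only the growth rate of $D$.

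\begin{defn}
The {\em Sobolev dimension} of $\TT^d_\theta$ is
$$
\delta(\theta):=\limsup_{R\to\infty}\frac{\log D(R)}{\log R}\in[d/2,d].
$$
\end{defn}

Thus $H^{s,p}\subset L^q$ holds for $s>\delta(\theta)(1/p-1/q)$ and fails for $s<\delta(\theta)(1/p-1/q)$.

\begin{thm}
Let $1<p<q<\infty$ and $s=d(1/p-1/q)$. The embedding $H^{s,p}\subset L^q$ is compact if and only if some entry of $\theta$ is irrational. Furthermore, $\delta(\theta)=d/2$ for Lebesgue almost every $\theta$.
\end{thm}

\proof
By Theorem~\ref{th:main}, compactness means that $N(R)=o(R^d)$. If $\theta$ is rational with common denominator $Q$, then every $k\in Q\ZZ^d$ with $|k|\leq R$ contributes to $N(R)$, and compactness fails. Suppose instead that the $i$-th row of $\theta$ has an irrational entry. By Weyl's theorem, $(\theta k)_i$ becomes equidistributed modulo one as $k$ ranges over large cubes. For $R>2$ each $k$ contributes at most once to $N(R)$. Hence $\limsup R^{-d}N(R)\lesssim\ep$ for every $\ep>0$.

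For the last claim, note that $N$ depends only on $\theta$ modulo integer skew-symmetric matrices, and choose $\theta$ uniformly in the resulting torus. Let $0<|k|\leq R$, and write $k=jk_0$ with $j\geq1$ and $k_0$ primitive. Then $\theta k$ is uniformly distributed on the subtorus $\{x\in\TT^d:k_0\cdot x\in\ZZ\}$, which has $(d-1)$-dimensional volume $|k_0|$. Its lift to $\RR^d$ consists of hyperplanes at spacing $1/|k_0|\geq1/R$, at most three of which meet the ball $|x|\leq1/R$. So the expected contribution of $k$ to $N(R)$ is $\lesssim R^{1-d}/|k_0|$. For $R\geq1$ it follows that
$$
\int N(R)\D\theta\lesssim1+R^{1-d}\sum_{j\leq R}(R/j)^{d-1}\lesssim\log(2R).
$$
The series $\sum_{j\geq1}j^{-3}N(2^j)$ has finite expectation and so converges almost everywhere. Wherever it converges, $\delta(\theta)=d/2$.
\endproof

\section{The Noncommutative Two-Torus}\label{se:two}

We close with the case $d=2$, in which the concentration function can be computed. From now on $\theta$ is an irrational number, identified with the matrix $\left(\begin{smallmatrix}0&\theta\\-\theta&0\end{smallmatrix}\right)$.

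\subsection{Continued fractions}
Let $a_n$ be the partial quotients of $\theta$, let $p_n/q_n$ be its convergents, with $q_{-1}=0$ and $q_0=1$, and put $\ep_n:=|q_n\theta-p_n|$. We recall that
\begin{equation}\label{cf}
q_{n+1}=a_{n+1}q_n+q_{n-1},\qquad\ep_{n-1}=a_{n+1}\ep_n+\ep_{n+1},\qquad q_{n+1}<1/\ep_n<2q_{n+1}.
\end{equation}
The $q_n$ grow at least as fast as the Fibonacci numbers, so $\sum_n(1+\log q_n)/q_n$ is bounded by an absolute constant.

\begin{lem}\label{le:two}
Let $q_n\leq R\leq q_{n+1}$. Then $D(R)\asymp\min(R^2/q_n,\,q_{n+1})$. Moreover, for all unit vectors $\xi,\eta$ in any $\theta$-representation,
$$
\sum_kg_R(k)\,|\la W_k\xi,\eta\ra|^2\leq\min(R^2/q_n,\,1/\ep_n)+4R .
$$
\end{lem}

\proof
The lattice $\Gamma_R$ is isometric to the orthogonal sum of two copies of
$$
\Lambda:=\{(j/R,\,R(j\theta-m)):j,m\in\ZZ\},
$$
which has covolume one. The primitive vector of $\Lambda$ with $(j,m)=(q_n,p_n)$ has length $\lambda$, where $\lambda^2=q_n^2/R^2+R^2\ep_n^2\leq2$. We use \eqref{poisson}, \eqref{fibre} and the elementary bound $\Theta(a^{-1}\ZZ)\leq1+a$ to get
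$$
\frac{\sqrt2}{\lambda}\leq\Theta(\Lambda/\sqrt2)\leq\frac{\sqrt2}{\lambda}\Big(1+\frac{\lambda}{\sqrt2}\Big)\big(1+\sqrt2\lambda\big)\leq\sqrt2\,\Big(\frac1\lambda+4\Big).
$$
Hence $D(R)\asymp R/\lambda$, which is the first claim. The bound in Proposition~\ref{pr:upper} is at most $R/\lambda+4R$, and $\lambda\geq\max(q_n/R,R\ep_n)$ gives the second.
\endproof

Recall that the irrationality exponent of $\theta$ is $\mu(\theta)=1+\limsup_n\log q_{n+1}/\log q_n$. It takes every value in $[2,\infty]$.

\begin{prop}
The Sobolev dimension of $\TT^2_\theta$ is $2-2/\mu(\theta)$.
\end{prop}

\proof
On $[q_n,q_{n+1}]$ the ratio $\log\min(R^2/q_n,q_{n+1})/\log R$ is largest at $R^2=q_nq_{n+1}$. There it equals $2\log q_{n+1}/\log(q_nq_{n+1})$, and Lemma~\ref{le:two} gives the result.
\endproof

\subsection{The borderline space $H^1$}
For a polynomial $x$ put $\|\nabla x\|_2^2:=4\pi^2\sum_k|k|^2|x_k|^2$. Let $C(\theta)\in(0,\infty]$ be the best constant in
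$$
\|x-\tau(x)\|_\infty^2\leq C(\theta)\,\|\nabla x\|_2^2 .
$$
The {\em Brjuno sum} of $\theta$ is $B(\theta):=\sum_{n\geq0}(\log q_{n+1})/q_n$, and $\theta$ is a {\em Brjuno number} if this is finite. To compare the two quantities with the right coefficient, we replace the states of \S\ref{se:scales} by explicit ones, built from the Ostrowski expansion of integers.

\begin{lem}\label{le:digits}
Put $h_n:=\lfloor\sqrt{a_{n+1}}\rfloor$. For each $M\geq0$ there is a state $\omega$ such that
$$
S_\omega(R)\geq\frac{R^2}{q_n}\Big(1-\frac2t-\frac{5t}{h_n}\Big)\qquad\text{whenever}\quad R=tq_n,\quad1\leq t\leq h_n,\quad 0\leq n\leq M.
$$
\end{lem}

\proof
Let $X$ be the set of integers $\sum_{n=0}^Mb_nq_n$ with digits $0\leq b_n<h_n$. Since $h_i\leq a_{i+1}$, the relations \eqref{cf} give the telescoping bounds
\begin{equation}\label{digits}
\sum_{i<n}(h_i-1)q_i<q_n,\qquad\sum_{i>n}(h_i-1)\ep_i\leq\ep_n .
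\end{equation}
By the first of these, an element of $X$ determines its digits.

Represent $A_\theta$ on $\ell^2(\ZZ)$, with $U_{(1,0)}$ acting as multiplication by $\e(\theta j)$ and $U_{(0,1)}$ as the forward shift. Let $\omega$ be the state given by the normalised indicator function of $X$. Expanding $|\omega(U_k)|^2$ and applying Poisson summation in $k_1$, we find
\begin{equation}\label{quad}
S_\omega(R)=\frac{R}{|X|^2}\sum_{j,j',l}e^{-\pi l^2/R^2}\sum_{m\in\ZZ}e^{-\pi R^2(\theta(j-j')-m)^2},
\end{equation}
where the outer sum is over triples such that $j$, $j'$, $j+l$ and $j'+l$ all lie in $X$.

All terms are positive, so we may keep only some of them. Fix $n\leq M$ and write $h=h_n$. We keep the triples
$$
j=u+bq_n+w,\qquad j'=u+b'q_n+w',\qquad l=u'-u+cq_n .
$$
Here $u,u'\in X$ involve only digits of index below $n$, and $w,w'\in X$ only digits of index above $n$, while $b,b',b+c,b'+c$ lie in $[0,h)$. These triples are distinct, and for each $c$ with $|c|<h$ there are $|X|^2(1-|c|/h)^2$ of them. By \eqref{digits} and \eqref{cf} they satisfy
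$$
|l|\leq(|c|+1)q_n,\qquad\dist(\theta(j-j'),\ZZ)\leq h\ep_n\leq\frac{h}{a_{n+1}q_n}\leq\frac1{hq_n}.
$$
For $R=tq_n$, the formula \eqref{quad} therefore gives
$$
S_\omega(R)\geq R\,e^{-\pi t^2/h^2}\sum_{|c|<h}\Big(1-\frac{|c|}h\Big)^2e^{-\pi(|c|+1)^2/t^2}.
$$
The last sum is at least $\sum_{c\in\ZZ}(1-2|c|/h)\,e^{-\pi(|c|+1)^2/t^2}$. Now
$$
\sum_{c\in\ZZ}e^{-\pi(|c|+1)^2/t^2}\geq\Theta(t^{-1}\ZZ)-2\geq t-2,\qquad\sum_{c\geq1}c\,e^{-\pi(c+1)^2/t^2}\leq\int_0^\infty xe^{-\pi x^2/t^2}\D x=\frac{t^2}{2\pi}.
$$
So the sum is at least $tY$, where $Y:=\max(0,\,1-2/t-t/h)\leq1$. Finally $e^{-\pi t^2/h^2}Y\geq Y-\pi t/h$ for $t\leq h$, and $Rt=R^2/q_n$.
\endproof

\begin{thm}\label{th:brjuno}
There is an absolute constant $C_0$ such that, for every irrational $\theta$,
$$
\frac{B(\theta)}{4\pi}-C_0\leq C(\theta)\leq\frac{B(\theta)}{4\pi}+C_0 .
$$
In particular $C(\theta)$ is finite if and only if $\theta$ is a Brjuno number.
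\end{thm}

\proof
By the Cauchy--Schwarz inequality and its case of equality,
$$
C(\theta)=\sup\sum_{k\neq0}\frac{|\la W_k\xi,\eta\ra|^2}{4\pi^2|k|^2}=\frac1{2\pi}\sup\int_0^\infty\sum_{k\neq0}g_R(k)\,|\la W_k\xi,\eta\ra|^2\,\frac{\mathrm{d}R}{R^3},
$$
the supremum being over all $\theta$-representations and all unit vectors $\xi,\eta$.

The range $R\leq1$ contributes at most $\int_0^1\sum_{k\neq0}g_R(k)R^{-3}\D R<\infty$ to the integral. For $R\geq1$ we use Lemma~\ref{le:two}. The term $4R$ contributes $4$ in total. The other term, split at $R^2=q_n/\ep_n$, gives
$$
\int_{q_n}^\infty\min\Big(\frac{R^2}{q_n},\frac1{\ep_n}\Big)\frac{\mathrm{d}R}{R^3}=\frac1{2q_n}\Big(\log\frac1{q_n\ep_n}+1\Big)\leq\frac{\log q_{n+1}+2}{2q_n}.
$$
Summing over $n$, we obtain $2\pi C(\theta)\leq\tfrac12B(\theta)+O(1)$.

For the reverse inequality take the state of Lemma~\ref{le:digits}. The intervals $[q_n,h_nq_n]$ lie in $[1,\infty)$ and have disjoint interiors, and $S_\omega\geq1$ everywhere. Therefore
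\begin{align*}
2\pi C(\theta)\geq\int_0^\infty\big(S_\omega(R)-1\big)\frac{\mathrm{d}R}{R^3}
&\geq\sum_{n\leq M}\frac1{q_n}\int_1^{h_n}\Big(1-\frac2t-\frac{5t}{h_n}\Big)\frac{\mathrm{d}t}t-\frac12\\
&\geq\sum_{n\leq M}\frac{\log h_n-7}{q_n}-\frac12 .
\end{align*}
Since $h_n^2\geq a_{n+1}/4\geq q_{n+1}/8q_n$, letting $M\to\infty$ gives $2\pi C(\theta)\geq\tfrac12B(\theta)-O(1)$.
\endproof

On the ordinary two-torus, the product of two functions of finite energy need not have finite energy. The theorem tells us exactly when the deformation removes this defect.

\begin{cor}
For irrational $\theta$ the following are equivalent:
\begin{enumerate}[\hspace{0.5cm}(i)]
\item $\theta$ is a Brjuno number;
\item $H^1(\TT^2_\theta)$ is contained in $A_\theta$;
\item $H^1(\TT^2_\theta)$ is closed under multiplication.
\end{enumerate}
\end{cor}

\proof
Conditions (i) and (ii) are equivalent by Theorem~\ref{th:brjuno}, the density of polynomials and the closed graph theorem. The Leibniz rule shows that (ii) implies (iii). Assume (iii). The product is continuous from $H^1\times H^1$ to $L^1$, so the closed graph theorem and uniform boundedness give $\|xy\|_{1,2}\leq C\|x\|_{1,2}\|y\|_{1,2}$ for some $C$. For a self-adjoint polynomial $x$ it follows that
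$$
\|x\|_\infty=\lim_{n\to\infty}\|x^n\|_2^{1/n}\leq C\|x\|_{1,2}.
$$
Taking real and imaginary parts and using density once more, we obtain (ii).
\endproof

\end{document}
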